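\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{\bf Example}
\newtheorem{rem}[theorem]{\bf Remark}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb C}
\newcommand{\go}{\mathfrak}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}

\title{Finiteness of modules induced from epimorphic subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be an epimorphic subgroup of a linear algebraic group $G$ over $\C$, that is, a closed subgroup with $\C[G]^H=\C$. Bien and Borel asked whether the $G$-module induced from a finite dimensional $H$-module is always finite dimensional. Bien, Borel and Koll\'ar proved this when $G/H$ contains enough complete rational curves. We prove it for all $G$ and $H$. To a solvable subgroup of a semisimple group we attach a vector in a reducible representation of parabolic type. We show first that the subgroup is epimorphic exactly when this vector is regular and quasi-irreducible, in a sense analogous to that of Rubenthaler's work on prehomogeneous vector spaces. The resulting bracket relation then gives the finiteness. Finally we deduce a finite generation theorem for modules of covariants of non reductive groups.
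\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $G$ be a linear algebraic group over $\C$ and $H$ a closed subgroup, acting on $\C[G]$ by right translations. All modules are rational. The module induced from an $H$-module $E$ is
$$\Ind_H^GE=(\C[G]\otimes E)^H .$$
It is the space of sections of the homogeneous vector bundle on $G/H$ with fibre $E$. The subgroup $H$ is called \emph{epimorphic} if $\C[G]^H=\C$. Equivalently, in every $G$-module the vectors fixed by $H$ are fixed by $G$. Parabolic subgroups are epimorphic, but there are many others, for which $G/H$ is not complete.

These subgroups were studied by Bien and Borel \cite{BB}, who considered the property
\begin{itemize}
\item[(F)] $\Ind_H^GE$ is finite dimensional for every finite dimensional $H$-module $E$.
\end{itemize}
For connected $G$, property (F) implies that $H$ is epimorphic, because $\C[G]^H$ is then a finite dimensional domain. They raised the question of the converse.

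Property (F) is clear if $G/H$ has a normal projective completion whose boundary has codimension at least two. Such completions need not exist, as is shown by examples derived from counterexamples to Hilbert's fourteenth problem (\cite{BBK}, \cite{Av}). The closest earlier work is that of Bien, Borel and Koll\'ar \cite{BBK}. They prove (F) when general points of $G/H$ can be joined by chains of complete rational curves. This covers the epimorphic subgroups normalized by a maximal torus, and those containing Borel subgroups of enough copies of $SL_2$. We refer to \cite[\S23]{Gr}, \cite{Ar} and \cite{Br} for further results. To our knowledge the general case has remained open, even for $G$ semisimple.

\subsection{}
One may suppose that $H$ is the semidirect product of a torus $S$ and a unipotent group $N$. Let $e_1,\dots,e_n$ be $S$-weight vectors generating the Lie algebra of $N$. A vector $e_i$ gives a complete rational curve in $G/H$ if it belongs to an $\go{sl}_2$-triple whose semisimple element is tangent to $S$. The difficulty is that this may fail for every $e_i$ (Example \ref{example}).

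Rubenthaler met the same difficulty for prehomogeneous vector spaces (abbreviated to $PV$) in \cite{Ru}. For an irreducible $PV$ of parabolic type, the existence of such a triple is equivalent to regularity, but the irreducible components of a regular $PV$ need not be regular. His remedy is to treat regularity as a property of a whole block of components, to control it by reductive subgroups, and to take as building blocks the minimal regular ones, which he calls quasi-irreducible. He then treats the summands in turn, each under the isotropy subgroup of the preceding ones.

We likewise consider the whole block $(e_1,\dots,e_n)$. The ambient representation is usually not prehomogeneous, but we borrow the terminology of \cite{Ru}. The $\go{sl}_2$-triples are replaced by a single relation
$$[e_1,e_1^*]+\dots+[e_n,e_n^*]=c\,\sigma ,$$
where $\sigma$ is tangent to $S$ and $*$ is the adjoint for a compact form. This relation yields an estimate which takes the place of the rational curves.

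The relation comes from minimal vectors, as in Kempf and Ness \cite{KN}, with a twist by a character as in King \cite{Ki}. The choice of $\sigma$ is close to an argument of Weiss \cite{We}. The estimate is analogous to the one used on CR manifolds with trace free Levi form \cite{HN}.

\subsection{}
Section 2 defines regular and quasi-irreducible (abbreviated to $Q$-irreducible) systems, and establishes the relation above.

In section 3.1 we show that a regular system lies in a smallest reductive subgroup. In section 3.2 we prove that a connected solvable subgroup of a semisimple group is epimorphic if and only if its system is $Q$-irreducible.

Section 4 contains the main result, Theorem \ref{main}: \emph{every epimorphic subgroup of a linear algebraic group in characteristic zero has property} (F). The group $G$ is not supposed to be reductive. Two consequences are given in section 4.4.

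\section{Regular systems}

\subsection{Systems of parabolic type}
In sections 2 and 3, $L$ is a connected semisimple group and $B$ is the Killing form of its Lie algebra $\go l$. We fix a closed connected solvable subgroup $H=S\ltimes N$, with $S$ a torus and $N$ unipotent. Lie algebras are denoted by gothic letters.

Choose a maximal compact subgroup $K$ of $L$ containing the maximal compact subgroup of $S$. Let $x\mapsto x^*$ be the antilinear map of $\go l$ equal to $-1$ on $\go k$. In an $L$-module with a $K$-invariant hermitian product, $x^*$ acts by the adjoint of $x$. On $\go l$ we use the norm $\|x\|^2=B(x,x^*)$. We identify a one-parameter subgroup with its derivative at $1$. The one-parameter subgroups $\sigma$ of $S$ satisfy $\sigma^*=\sigma$.

Let $L_0$ be the centralizer of $S$ in $L$. It is connected and reductive, and it preserves the weight spaces $\go l_\alpha$ of $S$ in $\go l$. The map $*$ exchanges $\go l_\alpha$ and $\go l_{-\alpha}$.

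\begin{definition}
A system for $H$ is a vector
$$e=(e_1,\dots,e_n)\in W=\go l_{\alpha_1}\oplus\dots\oplus\go l_{\alpha_n}$$
whose components generate the Lie algebra $\go n$. Repeated weights and zero components are allowed.
\end{definition}

If $g\in L_0$, then $g.e$ is a system for $gHg^{-1}=S\ltimes gNg^{-1}$. Suppose that $S$ is the connected centre of a standard Levi subgroup and that the $\alpha_i$ are the restrictions of the remaining simple roots. Then $(L_0,W)$ is a $PV$ of parabolic type in the sense of \cite[\S4.1]{Ru}.

\begin{example}\label{example}
Let $L=SL_{n+1}$ with $n\geq2$, let $S$ be the image of $\sigma=\operatorname{diag}(1,\dots,1,-n)$, and let $e_i$ be the elementary matrix $E_{i,n+1}$. Every nonzero element of $\go n$ has rank one, so none belongs to an $\go{sl}_2$-triple with semisimple element in $\go s$. Nevertheless $\sum_i[e_i,e_i^*]=\sigma$. Here $L_0\simeq GL_n$ and $W$ is the space of $n\times n$ matrices. It is a regular $PV$, and no proper nonzero invariant subspace is regular.
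\end{example}

\subsection{Regularity and quasi-irreducibility}
Let $\sigma$ be a one-parameter subgroup of $S$, and let $\go l^j$ be the eigenspace of $\ad\sigma$ for the eigenvalue $j$. The character
$$\chi_\sigma(g)=\prod_j\det(\Ad g|_{\go l^j})^j$$
of $L_0$ has differential $B(\sigma,\cdot)$. Let $L_0$ act on $W\oplus\C$, the action on $\C$ being by $\chi_\sigma^{-1}$.

\begin{definition}
{\rm a)} The system $e$ is called $\sigma$-regular if the $L_0$-orbit of $(e,1)$ is closed in $W\oplus\C$.

{\rm b)} It is called $Q$-irreducible if it is $\sigma$-regular for some $\sigma$, and if no proper reductive subgroup of $L$ contains $H$.
\end{definition}

We shall use Matsushima's criterion \cite{Ma}: a homogeneous space of a reductive group is affine if and only if the isotropy subgroup is reductive. The first assertion below explains the terminology. Together with \cite[Proposition 2.1.4]{Ru}, it shows that if a $\sigma$-regular system has an open orbit, then $(L_0,W)$ is a regular $PV$.

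\begin{prop}\label{bracket}
Suppose that $e$ is $\sigma$-regular. Then:

{\rm 1)} Some relatively invariant polynomial on $W$, with character $\chi_\sigma^m$ where $m\geq1$, does not vanish at $e$. The isotropy subgroup of $e$ in $L_0$ is reductive.

{\rm 2)} After replacing $e$ by an $L_0$-conjugate, there exists $c>0$ such that
\begin{equation}\label{eq-bracket}
\sum_{i=1}^n[e_i,e_i^*]=c\,\sigma .
\end{equation}
\end{prop}

\begin{proof}
1) The orbit of $(e,1)$ and the subspace $W\oplus0$ are disjoint, closed and stable. Hence some invariant polynomial $\sum_{m\geq1}f_m(w)z^m$ is nonzero at $(e,1)$. One of the $f_m$ is the required relative invariant. It follows that $\chi_\sigma^m$ is trivial on the isotropy subgroup of $e$. This subgroup therefore contains the isotropy subgroup of $(e,1)$ with finite index, and the latter is reductive by Matsushima's criterion.

2) The function $\sum_i\|w_i\|^2+|z|^2$ attains its minimum on the closed orbit. After conjugation we may suppose that it does so at $(e,z)$, with $z\neq0$. Differentiating along $\exp(tx)$, for $x=x^*\in\go l_0$, we get
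$$0=\sum_iB([x,e_i],e_i^*)-|z|^2B(\sigma,x)=B\Bigl(x,\ \sum_i[e_i,e_i^*]-|z|^2\sigma\Bigr).$$
The second argument belongs to $\go l_0$ and is fixed by $*$. Taking it for $x$ shows that it is zero.
\end{proof}

\section{The structure of epimorphic subgroups of semisimple groups}

\subsection{The reductive subgroup of a regular system}

\begin{theorem}\label{hull}
Let $e$ be a system for $H$ satisfying \eqref{eq-bracket}. Let $\go m$ be the Lie algebra generated by the $e_i$ and the $e_i^*$. Then:

{\rm 1)} $\go m$ is the Lie algebra of a closed connected subgroup $M$ normalized by $S$, and $R=MS$ is a reductive subgroup containing $H$.

{\rm 2)} $V^H=V^R$ for every $L$-module $V$, and $R$ is the smallest reductive subgroup of $L$ containing $H$.

{\rm 3)} $R=L$ if and only if $\go m=\go l$.
\end{theorem}

\begin{proof}
1) The $e_i$ and $e_i^*$ are nilpotent weight vectors. The subgroups $\exp\C e_i$ and $\exp\C e_i^*$ are therefore closed and normalized by $S$. They generate a closed connected subgroup $M$ with Lie algebra $\go m$ \cite[\S7]{Bo}. Clearly $H\subset R$, and $\go r=\go m+\go s$ is stable under $*$.

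Let $x$ be tangent to the unipotent radical of $R$. It acts by zero on the composition factors of the $R$-module $\go l$, so $B(x,\go r)=0$. In particular $B(x,x^*)=0$, and $x=0$. Thus $R$ is reductive.

2) We may suppose $V$ finite dimensional, with a $K$-invariant hermitian product. If $v\in V^H$, then $e_iv=0$ and $\sigma v=0$, so that
$$\sum_i\|e_i^*v\|^2=\sum_i([e_i,e_i^*]v,v)=c\,(\sigma v,v)=0 .$$
Hence $v$ is killed by $\go m$ and fixed by $R$.

Let $R'$ be a reductive subgroup containing $H$. As $L/R'$ is affine, $R'$ is the isotropy subgroup of a vector in some $L$-module. This vector is fixed by $R$, so $R\subset R'$.

3) If $R=L$, then $M$ is normal in $L$ with commutative quotient, so $M=L$. The converse is clear.
\end{proof}

\subsection{Epimorphic subgroups and $Q$-irreducible systems}

\begin{theorem}\label{criterion}
Let $e$ be any system for $H$. The following conditions are equivalent:

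{\rm i)} $H$ is epimorphic in $L$.

{\rm ii)} $e$ is $Q$-irreducible.

{\rm iii)} After conjugation by an element of $L_0$, the system satisfies \eqref{eq-bracket} for some $\sigma$ and some $c>0$, and the $e_i$ and $e_i^*$ generate $\go l$.
\end{theorem}

\begin{proof}
The implications ii) $\Rightarrow$ iii) $\Rightarrow$ i) follow from Proposition \ref{bracket} and Theorem \ref{hull}.

i) $\Rightarrow$ ii): A reductive subgroup $R'\supset H$ equals $L$, because $L/R'$ is affine and carries only constant functions. It remains to find $\sigma$.

Let $V_1,\dots,V_r$ be irreducible $L$-modules whose highest weights $\varpi_1,\dots,\varpi_r$ are positive multiples of the fundamental weights. Let $\Pi$ be the finite set of characters by which $S$ acts on the $H$-stable lines of these modules.

Suppose that a nonempty sum of elements of $\Pi$, with repetitions allowed, is zero. The tensor product of the corresponding eigenvectors is fixed by $H$, hence by $L$. Each factor then spans an $L$-stable line in some $V_j$, which is absurd. By Gordan's theorem on linear inequalities, there is therefore a one-parameter subgroup $\sigma$ of $S$ such that
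$$\pi(\sigma)>0\quad\text{for all }\pi\in\Pi .$$

Suppose that $e$ is not $\sigma$-regular. By the Hilbert--Mumford criterion \cite[Theorem 1.4]{Ke}, there is a nontrivial one-parameter subgroup $\tau$ of $L_0$ such that $\tau(t).(e,1)$ has a limit when $t\to0$. On the summand $\C$ this means that
$$B(\sigma,\tau)\leq0 .$$
On $W$ it means that each $e_i$ lies in the sum $\go p$ of the eigenspaces of $\ad\tau$ with nonnegative eigenvalues. The parabolic subgroup $P$ with Lie algebra $\go p$ thus contains $N$. It also contains $S$, which commutes with $\tau$.

Choose a maximal torus containing $S$ and $\tau$, and simple roots $\beta_1,\dots,\beta_r$ with $\beta_j(\tau)\geq0$. On the Lie algebra of this torus we have $B(\tau,\cdot)=\sum_jc_j\varpi_j$, where $c_j$ is a positive multiple of $\beta_j(\tau)$. The $c_j$ are not all zero. If $c_j>0$, the highest weight line of $V_j$ is stable under $P$, hence under $H$, so $\varpi_j|_S\in\Pi$. Therefore $B(\tau,\sigma)>0$, a contradiction.
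\end{proof}

\section{Finiteness of induced modules}

\subsection{Two lemmas}
For a character $\chi$ of a subgroup $H$ of $G$ we put
$$\C[G]_\chi=\{f\in\C[G]\ |\ f(gh)=\chi(h)f(g)\text{ for }g\in G,\ h\in H\}=\Ind_H^G\chi^{-1}.$$

\begin{lemma}\label{reduction}
To prove {\rm (F)} for all epimorphic subgroups, it is enough to prove that every $\C[G]_\chi$ is finite dimensional in the following situation:
\begin{itemize}
\item $G=L\ltimes U$, with $L$ connected semisimple (possibly trivial) and $U$ unipotent;
\item $H=S\ltimes N$ is connected, solvable and epimorphic, and $S\subset L$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $H$ be epimorphic in $G$, and let $G_1$ be the subgroup generated by the unipotent elements of $G$. It has the form $L\ltimes U$, and the identity component of $G/G_1$ is a torus. Hence $G/G_1H$ is affine. It carries only constant functions, so $G=G_1H$ and $G/H=G_1/(G_1\cap H)$. We may thus replace $G$ by $G_1$ and $H$ by $G_1\cap H$.

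The domain $\C[G]^{H^\circ}$ is integral over $\C[G]^H=\C$, so $H^\circ$ is epimorphic. A Borel subgroup $H'$ of $H^\circ$ has the same invariants as $H^\circ$, and $\Ind_H^GE\subset\Ind_{H'}^GE$. We replace $H$ by $H'$. Then $E$ has a filtration with one dimensional quotients, and induction is left exact. Finally, by the conjugacy of maximal tori, $L$ can be chosen to contain $S$.
\end{proof}

The next lemma rests on the Chow--Rashevskii theorem (see \cite[Chapter 2]{Mo}), in the following form. If $X_1,\dots,X_m$ generate the Lie algebra of a real Lie group, then for every $\varepsilon>0$ the products
\begin{equation}\label{eq-chow}
g=\exp(t_1X_{j_1})\cdots\exp(t_sX_{j_s}),\qquad |t_1|+\dots+|t_s|\leq\varepsilon ,
\end{equation}
form a neighbourhood of $1$.

\begin{lemma}\label{compact}
Let $\rho$ be a unitary representation of a real Lie group $J$. Suppose that every neighbourhood of $1$ carries a probability measure $\mu$ such that $\rho(\mu)=\int\rho(g)\,d\mu(g)$ is a compact operator. Let $X_1,\dots,X_m$ generate the Lie algebra of $J$, and let $C>0$. If $F$ is a space of smooth vectors such that
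$$\|X_jf\|\leq C\|f\|\qquad(f\in F,\ 1\leq j\leq m),$$
then $F$ is finite dimensional.
\end{lemma}

\begin{proof}
For $f\in F$ we have $\|\rho(\exp tX_j)f-f\|\leq C|t|\,\|f\|$. As $\rho$ is unitary,
$$\|\rho(gg')f-f\|\leq\|\rho(g)f-f\|+\|\rho(g')f-f\| .$$
Take $\varepsilon=1/(2C)$. Then $\|\rho(g)f-f\|\leq\frac12\|f\|$ for every $g$ of the form \eqref{eq-chow}. Choose $\mu$ carried by this neighbourhood, with $\rho(\mu)$ compact. We obtain $\|\rho(\mu)f\|\geq\frac12\|f\|$ on $F$. A compact operator cannot be bounded below on an infinite dimensional space.
\end{proof}

\subsection{The case of a commutative unipotent radical}

\begin{prop}\label{abelian}
In the situation of Lemma \ref{reduction}, suppose that $U$ is commutative. Then every $\C[G]_\chi$ is finite dimensional.
\end{prop}

\begin{proof}
We view $U$ as an $L$-module, so that $\go g=\go l\oplus U$. Choose $K$ as in section 2.1, and a $K$-invariant hermitian product on $U$, linear in the first variable. Take a basis of $\go n$ made of $S$-weight vectors
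$$x_i=e_i+u_i,\qquad e_i\in\go l_{\alpha_i},\quad u_i\in U_{\alpha_i}.$$
We are free to conjugate $H$ by the centralizer $L_0\ltimes U^S$ of $S$. We normalize the two summands in turn.

\medskip
$\bullet$ \emph{The first summand.} The image of $H$ in $G/U=L$ is epimorphic, and $e=(e_i)$ is a system for it. By Theorem \ref{criterion} we may suppose that \eqref{eq-bracket} holds and that the $e_i$ and $e_i^*$ generate $\go l$.

\medskip
$\bullet$ \emph{The second summand.} Conjugation by $w\in U^S$ leaves $e$ unchanged and replaces $u_i$ by $u_i-e_iw$. Choose $w$ so as to minimize $\sum_i|u_i-e_iw|^2$. After this conjugation, $\sum_i(u_i,e_iw')=0$ for all $w'\in U^S$. The vector $\sum_ie_i^*u_i$ is thus orthogonal to $U^S$. It also belongs to $U^S$, so
\begin{equation}\label{eq-harmonic}
\sum_ie_i^*u_i=0 .
\end{equation}

\medskip
$\bullet$ \emph{A unitary representation.} Write $f(l,v)$ for the value of $f\in\C[G]$ at the product $lv$, where $l\in L$ and $v\in U$. Put
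$$\|f\|^2=\int_K\int_U|f(k,v)|^2e^{-|v|^2}\,dv\,dk .$$
This is a norm, since $K$ is Zariski dense in $L$. The completion of $\C[G]$ is $\mathcal H=L^2(K)\widehat\otimes\mathcal F$, where $\mathcal F$ is the Bargmann--Fock space of $U$ \cite[Chapter 1]{Fo}.

Let $G$, and hence $\go g$, act on $\C[G]$ by right translations. An element $k'\in K$ sends $f$ to $f(kk',k'^{-1}.v)$, which is a unitary operation. So the adjoint of $x\in\go l$ is $x^*$. An element $u\in U\subset\go g$ acts by the derivative in the direction $u$. Its adjoint $u^*$ is the multiplication by the function $v\mapsto(v,u)$. We have
$$[x,u]=xu,\qquad[x,u^*]=-(x^*u)^*,\qquad[u,u'^*]=(u,u').$$
Thus, with $\overline U=\{u^*\,|\,u\in U\}$, the space
$$\go j_\C=\go l\oplus U\oplus\overline U\oplus\C$$
is a Lie algebra of operators, stable under $*$. Its skew-hermitian part $\go j$ is the Lie algebra of the semidirect product $J$ of $K$ and the Heisenberg group of $U$. The action of $\go j$ integrates to a unitary representation $\rho$ of $J$ on $\mathcal H$, for which the elements of $\C[G]$ are smooth vectors. The element $\exp(u-u^*)$ acts by $1\otimes T(u)$, where
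$$(T(u)\phi)(v)=e^{-|u|^2/2-(v,u)}\phi(v+u).$$

Let us check the hypothesis of Lemma \ref{compact}. Let $\varphi_1$ and $\varphi_2$ be continuous probability densities on $K$ and $U$, with small supports around $1$ and $0$. Let $\mu$ be the image of the product measure under $(k,u)\mapsto k\exp(u-u^*)$. Then
$$\rho(\mu)=\rho(\varphi_1)\circ(1\otimes T(\varphi_2)),\qquad T(\varphi_2)=\int_U\varphi_2(u)T(u)\,du .$$
The operator $T(\varphi_2)$ is the Weyl transform of a square integrable function, so it is a Hilbert--Schmidt operator on $\mathcal F$ \cite[Chapter 1]{Fo}. It is therefore the norm limit of the operators $P_dT(\varphi_2)$, where $P_d$ is the orthogonal projection onto the polynomials of degree at most $d$. On $L^2(K)\otimes P_d\mathcal F$, the operator $\rho(\varphi_1)$ has a continuous matrix valued kernel, so it is compact. Hence $\rho(\mu)$ is compact.

\medskip
$\bullet$ \emph{The $x_i$, the $x_i^*$ and $1$ generate $\go j_\C$.} Let $\go a$ be the subalgebra generated by the $x_i$ and $x_i^*$ in
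$$\go j_\C/\C=\go l\ltimes(U\oplus\overline U).$$
It projects onto $\go l$, so $Y=\go a\cap(U\oplus\overline U)$ is an $L$-submodule. It is stable under $*$. It is thus enough to show that $U\subset Y$.

Suppose not. By complete reducibility there is an $L$-linear map $p:U\oplus\overline U\to U'$ with $p(Y)=0$ and $p(U)=U'\neq0$. The image of $\go a$ in $\go l\ltimes U'$ is the graph of a $1$-cocycle $\go l\to U'$. By Whitehead's lemma this cocycle is $x\mapsto xw$ for some $w\in U'$. Hence
$$p(u_i)=e_iw\quad\text{for all }i .$$
As $u_i$ and $e_i$ have the same weight, we may replace $w$ by its component of weight zero.

Let $G$ act on $U'$, the group $L$ linearly and $u\in U$ by the translation by $p(u)$. This action is transitive. The point $-w$ is fixed by $S$, and the vector field of each $x_i$ vanishes there. So $H$ fixes $-w$, and the orbit map of $-w$ is a nonconstant $H$-invariant morphism $G\to U'$. This is impossible, because $H$ is epimorphic.

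It follows that $\go j$ is generated by the elements
\begin{equation}\label{eq-generators}
x_i-x_i^*,\qquad\sqrt{-1}\,(x_i+x_i^*),\qquad\sqrt{-1}\cdot1 .
\end{equation}

\medskip
$\bullet$ \emph{The estimate.} Put $b=\sum_i|u_i|^2$. By \eqref{eq-bracket} and \eqref{eq-harmonic},
$$\sum_i[x_i,x_i^*]=\sum_i[e_i,e_i^*]-\sum_ie_i^*u_i-\Bigl(\sum_ie_i^*u_i\Bigr)^*+b=c\,\sigma+b .$$
Let $f\in\C[G]_\chi$. Then $x_if=0$ and $\sigma f=d\chi(\sigma)f$. Therefore
$$\sum_i\|x_i^*f\|^2=\sum_i([x_i,x_i^*]f,f)=\bigl(c\,d\chi(\sigma)+b\bigr)\|f\|^2 .$$
So each operator in \eqref{eq-generators} is bounded on $\C[G]_\chi$, and Lemma \ref{compact} gives the result.
\end{proof}

\subsection{The finiteness theorem}

\begin{theorem}\label{main}
Let $G$ be a linear algebraic group over a field $k$ of characteristic zero, and let $H$ be a closed subgroup such that $k[G]^H=k$. Then $\Ind_H^GE$ is finite dimensional for every finite dimensional $H$-module $E$.
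\end{theorem}

\begin{proof}
The data are defined over a finitely generated field, which embeds in $\C$, and induction commutes with field extensions. So we may take $k=\C$ and place ourselves in the situation of Lemma \ref{reduction}. We argue by induction on the nilpotency class of $U$. The commutative case is Proposition \ref{abelian}.

Suppose that $U$ is not commutative, and let $Z$ be the last nontrivial term of its lower central series. It is normal in $G$ and central in $U$, and $\go z\subset[\go u,\go u]$. Let $G$ act on $F=\C[G]_\chi$ by left translations.

The image of $H$ in $G/Z$ is epimorphic, and $\chi$ descends to it because $H\cap Z$ is unipotent. As $Z$ is normal, $F^Z=\C[G/Z]_\chi$. This space is finite dimensional by induction.

Let $z_1,\dots,z_d$ be a basis of $\go z$. These elements act on $F$ by commuting locally nilpotent operators. So $F$ and its full linear dual $F^\vee$ are modules over $A=\C[[z_1,\dots,z_d]]$.

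Let $D$ be the $A$-module of linear forms on $A$ vanishing on some power of the maximal ideal. Its linear dual is $A$. Choose a linear projection $q:F\to F^Z$, and consider the $A$-linear map
$$F\longrightarrow D\otimes F^Z,\qquad f\longmapsto\bigl(a\mapsto q(af)\bigr).$$
It is injective on $F^Z$. Every nonzero submodule of $F$ has a nonzero intersection with $F^Z$, so the map is injective. By duality $F^\vee$ is a quotient of $A\otimes(F^Z)^\vee$. Thus it is a finitely generated $A$-module.

The Lie algebra $\go u$ acts on $F^\vee$ by $A$-linear maps. Let $\go q$ be a prime ideal in the support of $F^\vee$, with residue field $\kappa$. Then $F^\vee\otimes_A\kappa$ is a nonzero finite dimensional vector space over $\kappa$. The element $z_j$ acts on it by a scalar, its image in $\kappa$. It is also a sum of commutators, so its trace is zero. As $\kappa$ has characteristic zero, $z_j\in\go q$.

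The support of $F^\vee$ therefore contains no prime other than the maximal ideal. So $F^\vee$ has finite length, and $F$ is finite dimensional.
\end{proof}

\subsection{Consequences}
We return to the field $\C$. The first consequence concerns sheaves which need not be homogeneous.

\begin{cor}
If $H$ is epimorphic in $G$, then every torsion free coherent sheaf $\mathcal E$ on $G/H$ has a finite dimensional space of global sections.
\end{cor}

\begin{proof}
By Chevalley's theorem $G/H$ is an orbit in the projective space of a $G$-module. The line bundle $\mathcal O(1)$ is then ample and homogeneous. For large $m$ there is a surjection $\mathcal O(-m)^s\to\mathcal E^\vee$. It gives $\mathcal E\subset\mathcal E^{\vee\vee}\subset\mathcal O(m)^s$, and Theorem \ref{main} applies to $\mathcal O(m)$.
\end{proof}

The second consequence concerns subgroups which need not be epimorphic.

\begin{cor}
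Let $G$ be reductive, and let $H$ be a closed subgroup such that $\C[G]^H$ is finitely generated. Let $X$ be an affine $G$-variety and $E$ a finite dimensional $H$-module. Then the module of covariants $(\C[X]\otimes E)^H$ is finitely generated over $\C[X]^H$.
\end{cor}

\begin{proof}
Let $\widehat H$ be the subgroup of the elements of $G$ which fix $\C[G]^H$ pointwise. It has the same fixed vectors as $H$ in every $G$-module. It is observable, which means that every finite dimensional $\widehat H$-module is a submodule of a finite dimensional $G$-module (\cite{BHM}, \cite[\S\S1--2]{Gr}). Hence $H$ is epimorphic in $\widehat H$.

By Theorem \ref{main}, the module $E'=\Ind_H^{\widehat H}E$ is finite dimensional. Embed it in a finite dimensional $G$-module $V$. The tensor identity gives
$$(\C[X]\otimes E)^H=(\C[X]\otimes E')^{\widehat H}\subset(\C[X]\otimes V)^H .$$
The right hand side is the part of degree one of the algebra
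$$\C[X\times V^\vee]^H\simeq(\C[X\times V^\vee]\otimes\C[G]^H)^G ,$$
which is finitely generated because $G$ is reductive. Its part of degree zero, $\C[X]^H$, is therefore noetherian, and its part of degree one is a finitely generated module over $\C[X]^H$. The same then holds for any submodule.
\end{proof}

\begin{rem}
Our proof uses compact forms and a trace argument, and it says nothing about (F) in positive characteristic. It does not produce curves either. We do not decide whether $G/H$ is rationally connected in the sense of \cite{BBK} for every epimorphic $H$.
\end{rem}

\end{document}
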